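\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{step}{Step}

\begin{document}

\title[Instability of rapidly rotating stars]{Non-axisymmetric instability of rapidly rotating star solutions of the compressible Euler--Poisson equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
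The compressible Euler--Poisson equations describe self-gravitating gaseous stars. Among their rotating steady states are the Auchmuty--Beals stars, which minimise the energy for a prescribed mass and distribution of angular momentum, and for which several stability theorems are known under axisymmetric perturbations. We prove that, when the total angular momentum is large, every such star is linearly unstable to non-axisymmetric perturbations. The result covers all polytropes with $\gamma>\frac43$, white dwarfs, and general non-decreasing angular momentum profiles that grow at least linearly in the enclosed mass. The number of unstable azimuthal wavenumbers, and the ratio of the growth rate to the angular velocity, grow at least like a power of the angular momentum. We first show that the star leaves the axis and concentrates on thin rings whose cross-sections are Lane--Emden cylinders. The flow along a ring may be sheared at supersonic speed, which competes with gravitational fragmentation. We show that fragmentation always prevails by combining the virial identity, the bound given by the escape velocity, and a moment inequality for the dispersion function.
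\end{abstract}

\subjclass[2020]{35Q35, 35Q85, 35B35, 35A15, 35R35, 76E20, 76U05}
\keywords{Compressible Euler--Poisson equations; rotating stars; dynamical instability; non-axisymmetric perturbations; self-gravitating rings; variational methods.}

\maketitle
\tableofcontents

\section{Introduction}

A self-gravitating barotropic gas in $\R^3$ evolves according to the compressible Euler--Poisson equations (CEPEs)
\begin{equation}\label{EP}
\begin{cases}
\partial_t\rho+\nabla\cdot(\rho\bu)=0,\\[1mm]
\rho(\partial_t\bu+\bu\cdot\nabla\bu)+\nabla p(\rho)=\rho\nabla U,\qquad U=|\bx|^{-1}*\rho .
\end{cases}
\end{equation}
Here $\rho\geq0$ is the density, $\bu$ the velocity, $p$ the pressure, and $-U$ the gravitational potential. This is the Newtonian member of the family of attractive Euler--Riesz equations. The standard equations of state are the polytropic law $p=a_0\rho^\gamma$ and the white dwarf law, for which $p$ behaves like $\rho^{5/3}$ at low density and like $\rho^{4/3}$ at high density.

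\smallskip

The stability of non-rotating stars is well understood. Rein \cite{Rein} proved conditional nonlinear stability of energy minimisers, which covers $\gamma>\frac43$. Jang \cite{Jang} proved nonlinear instability for $\frac65<\gamma<\frac43$, and Lin--Zeng \cite{LZ} established a turning point principle for general pressure laws.

\smallskip

Rotating stars with arbitrarily large angular momentum were constructed by Auchmuty--Beals \cite{AB} as minimisers of the energy among axisymmetric configurations with a prescribed distribution of angular momentum. Caffarelli--Friedman \cite{CF} studied their shape, and Friedman--Turkington \cite{FT} obtained asymptotic estimates at large angular momentum. For a different construction, see Strauss--Wu \cite{SW}. Luo--Smoller \cite{LS1,LS2} proved conditional nonlinear stability of the minimisers, with no restriction on the size of the angular momentum. Charles \cite{Charles} recently gave a different compactness argument and extended this theorem to Riesz potentials, and Chen--Yuan \cite{CY} obtained finite-time relative entropy estimates. Lin--Wang \cite{LW} found a sharp criterion for linear stability, which Wang \cite{Wang} used to show that slow rotation lowers the critical exponent $\frac43$. All of these stability results concern axisymmetric perturbations. For such perturbations each fluid particle keeps its angular momentum, and this conservation law underlies the proofs.

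\smallskip

It has long been expected that a star which rotates fast enough is unstable to perturbations that break the axial symmetry. For a homogeneous incompressible fluid this is classical. Sufficiently flattened Maclaurin spheroids are dynamically unstable \cite{Chandra}, and long beaded disturbances grow on thin rings (Dyson \cite{Dyson}) and on cylinders (Chandrasekhar--Fermi \cite{ChF}). For compressible stars, the expectation rests on approximate and numerical calculations, such as those of Ostriker--Bodenheimer \cite{OB} and Toman--Imamura--Pickett--Durisen \cite{TIPD} for polytropes, and of Goodman--Narayan \cite{GN} for self-gravitating tori. To our knowledge, the instability has not been proved for compressible stars. The steady states are not explicit, they rotate differentially, and the eigenvalue problem is not self-adjoint. In particular, a direction of negative energy need not produce a growing mode.

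\smallskip

In this paper we prove the expected instability for the Auchmuty--Beals stars. We fix the pressure law, the mass and the shape of the angular momentum profile, and let the total angular momentum increase. Beyond a threshold, \emph{every} minimiser has exponentially growing non-axisymmetric modes (Theorem \ref{main}). Our hypotheses on the profile include all those allowed in the Newtonian case of the stability theorem of \cite{Charles}, as well as the profile of a Maclaurin spheroid. In \S\ref{sec:bounds} we find the scales of a rapidly rotating minimiser. In \S\ref{sec:rings} we show that it concentrates on thin rings and determine their cross-sections. In \S\ref{sec:limit} we study the limiting dispersion relation, and in \S\ref{sec:instab} we construct the growing modes.

\smallskip

The first difficulty is that a minimiser may consist of several rings of very different sizes. We do not classify the possible configurations. Instead, we rescale by the radius of the innermost ring. Only finitely many rings then rotate at a comparable rate. Everything further out rotates more slowly than the wave we construct, and can be eliminated by a sign argument which requires no knowledge of its shape.

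\smallskip

The second difficulty is shear. However thin a ring is, its angular momentum generally varies by a relative amount of order one across it. The resulting spread of velocities is supersonic. It enters the dispersion relation at the same order as self-gravity and does suppress the gravitational instability at some wavelengths. What we know about the distribution of velocities is that no particle exceeds the escape speed, and that the root mean square speed is half the escape speed. Lemma \ref{disp} shows that these two facts force a non-real root at some wavelength between the thickness of the ring and the geometric mean of its thickness and radius. This is the range in which the dispersion relation can be justified.

\section{Preliminaries and results}

We use cylindrical coordinates $(r,\theta,z)$ with basis $\be_r,\be_\theta,\be_z$. The pressure $p\in C([0,\infty))\cap C^1((0,\infty))$ is assumed to satisfy $p(0)=0$, $p'>0$ and, for some $\gamma>\frac43$,
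\begin{equation}\label{press}
\lim_{\rho\to0}p'(\rho)\rho^{1-\gamma}\in(0,\infty),\qquad \liminf_{\rho\to\infty}p(\rho)\rho^{-\frac43}>0 .
\end{equation}
This includes polytropes with $\gamma>\frac43$ and white dwarfs. We set
\[
h(\rho):=\int_0^\rho\frac{p'(s)}{s}\dd s,\qquad \Pi(\rho):=\int_0^\rho h(s)\dd s,\qquad n:=\frac1{\gamma-1},\qquad q:=\frac{2n+1}{2n+3}\in\Big(\frac13,1\Big).
\]

Fix a mass $M>0$, and let $m_\varrho(r)$ be the mass of a density $\varrho$ within distance $r$ of the axis. The square of the specific angular momentum is prescribed to be $QL(m_\varrho(r))$, where $L$ is a fixed profile and $Q>0$ is a parameter. The total angular momentum is thus proportional to $\sqrt Q$. We assume that $L$ is absolutely continuous on $[0,M]$ and that, for some $c,C>0$,
\begin{equation}\label{Lcond}
\begin{cases}
L(0)=0,\qquad L(m)\geq cm^2,\qquad 0\leq L'(m)\leq C(M-m)^{-q},\\[1mm]
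\text{either }L(m)/m^2\to\infty\text{ as }m\to0,\text{ or }L'(m)\leq Cm\text{ near }m=0 .
\end{cases}
\end{equation}

\begin{remark}\label{examples}
Condition \eqref{Lcond} holds in each of the following cases{\rm:}
\begin{enumerate}
\item[{\rm(a)}] $L\in C^1([0,M])$ is non-decreasing, $L(0)=0$, $L\not\equiv0$, and $L(am)\geq a^{4/3}L(m)$ for $0<a<1$. These are the Newtonian hypotheses of {\rm\cite[Theorem 2.5]{Charles}}.
\item[{\rm(b)}] $L=J^2$, where $J$ is Lipschitz and non-decreasing, $J(0)=0$ and $J(m)\geq cm$.
\item[{\rm(c)}] $L=J^2$ with $J(m)=1-(1-m/M)^{2/3}$, the profile of a Maclaurin spheroid.
\end{enumerate}
\end{remark}

The energy of an axisymmetric density is
\[
\mathcal G_Q(\varrho):=\int_{\R^3}\Big(\Pi(\varrho)+\frac{Q}{2}\,\frac{\varrho\, L(m_\varrho(r))}{r^2}-\frac12\varrho\,(|\bx|^{-1}*\varrho)\Big)\dd\bx .
\]
By Fubini's theorem, the rotational term can also be written as
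\begin{equation}\label{rot}
Q\int_0^\infty\Big(\int_0^{m_\varrho(s)}L(m)\dd m\Big)s^{-3}\dd s .
\end{equation}

\begin{definition}\label{star}
A \emph{rotating star} with parameter $Q$ is a continuous minimiser $\rho$ of $\mathcal G_Q$ among bounded, compactly supported, axisymmetric densities of mass $M$.
\end{definition}

Such minimisers exist for every $Q$, for polytropes with $\gamma>\frac43$ of any mass and for white dwarfs below a critical mass \cite{AB}. The minimisers of \cite[Theorem 3.11]{Charles} are also rotating stars in this sense. We never assume uniqueness.

Given a rotating star, we write $m=m_\rho$, $\Gamma=\{\rho>0\}$, and
\[
\Omega(r):=\frac{\sqrt{QL(m(r))}}{r^2},\qquad B(r):=\int_r^\infty s\,\Omega(s)^2\dd s,\qquad \Upsilon(r):=\frac{(r^4\Omega^2)'}{r^3}\geq0 .
\]
These are the angular velocity, the centrifugal potential and the Rayleigh discriminant. Since $L\circ m$ is non-decreasing,
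\begin{equation}\label{escape}
r^2\Omega(r)^2\leq 2B(r).
\end{equation}
The first variation of \eqref{rot} is $B$. The Euler--Lagrange equation (see \cite{AB} or \cite[Theorem 3.11]{Charles}) is therefore
\begin{equation}\label{EL}
h(\rho)=(U-B-\mu)_+\qquad\text{for }r>0,
\end{equation}
with a constant $\mu$. Letting $r\to\infty$ gives $\mu\geq0$. In particular, $(\rho,r\Omega\be_\theta)$ is a steady solution of \eqref{EP}.

Symmetric decreasing rearrangement in $z$ preserves the first two terms of $\mathcal G_Q$. By the strict Riesz inequality \cite[Theorem 3.9]{LL}, applied to pairs of vertical lines, it lowers the third unless $\rho$ is already symmetric decreasing about a horizontal plane. After a vertical translation, $\rho$ is thus even in $z$ and non-increasing in $|z|$.

\smallskip

We linearise in terms of the Lagrangian displacement $\bxi$, following Lynden-Bell--Ostriker \cite{LBO}. With $\bu=r\Omega\be_\theta$, the linearised equations are
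\begin{equation}\label{lin}
(\partial_t+\bu\cdot\nabla)^2\bxi-(\bxi\cdot\nabla)(\bu\cdot\nabla\bu)+\nabla\big(h'(\rho)\,\delta\rho-\delta U\big)=\boldsymbol 0,
\end{equation}
where $\delta\rho=-\nabla\cdot(\rho\bxi)$ and
\begin{equation}\label{dU}
\delta U(\bx):=\int_\Gamma\rho(\bx')\,\bxi(\bx')\cdot\nabla_{\bx'}|\bx-\bx'|^{-1}\dd\bx' .
\end{equation}
We call $\bxi:\Gamma\to\CC^3$ \emph{admissible} if there is a function $\delta\rho$ on $\Gamma$ such that
\[
\int_\Gamma\big(\rho|\bxi|^2+\rho\Upsilon|\xi_r|^2+h'(\rho)|\delta\rho|^2\big)\dd\bx<\infty
\]
and
\begin{equation}\label{cont}
\int_\Gamma\rho\,\bxi\cdot\nabla\bar\phi\dd\bx=\int_\Gamma\delta\rho\,\bar\phi\dd\bx
\end{equation}
for all $\phi\in H^1_{\rm loc}(\Gamma)$ with $\int_\Gamma(|\phi|^2/h'(\rho)+\rho|\nabla\phi|^2)\dd\bx<\infty$. The test functions need not vanish on $\partial\Gamma$, so \eqref{cont} includes the condition that no mass crosses the vacuum boundary.

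We say that $\bxi$ has \emph{wavenumber} $k$ if its cylindrical components are $e^{ik\theta}$ times functions of $(r,z)$. For such a field, $e^{-i\omega t}\bxi$ solves \eqref{lin} exactly when
\begin{equation}\label{mode}
\mathsf M\bxi=\nabla\big(h'(\rho)\,\delta\rho-\delta U\big),
\end{equation}
where
\[
\mathsf M\bxi:=(\omega-k\Omega)^2\bxi+2i(\omega-k\Omega)\Omega\,\be_z\times\bxi-(\Upsilon-4\Omega^2)\,\xi_r\be_r .
\]

\begin{definition}
A \emph{growing mode} with wavenumber $k$ and frequency $\omega$, $\im\omega>0$, is an admissible field $\bxi$ of wavenumber $k$, with $\delta\rho\not\equiv0$, that satisfies \eqref{mode} in the sense of distributions on $\Gamma$.
\end{definition}

\begin{theorem}[Instability of Rapidly Rotating Stars]\label{main}
Suppose $p$ satisfies \eqref{press} and $L$ satisfies \eqref{Lcond}. There exist $Q_0,\delta>0$, depending only on $p$, $L$ and $M$, with the following property. For every rotating star with $Q\geq Q_0$, there is an integer $k_0\geq Q^\delta$ such that each integer $k\in[k_0,2k_0]$ is the wavenumber of a growing mode with
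\[
\im\omega\geq Q^{\delta}\,\sup_\Gamma\Omega .
\]
\end{theorem}

\begin{remark}
The conditions in Remark {\rm\ref{examples}(a)} are invariant under $L\mapsto QL$. Hence, for large $Q$, the polytropes and white dwarfs to which the axisymmetric stability theorem {\rm\cite[Theorem 2.5]{Charles}} applies are linearly unstable in three dimensions. Their $e$-folding time is much shorter than one rotation period.
\end{remark}

\begin{remark}
Theorem {\rm\ref{main}} concerns the linearised equations, and we do not prove nonlinear instability. The threshold $Q_0$ comes from a compactness argument and is not explicit.
\end{remark}

The proof relies on a description of the stars which is of independent interest. Set
\[
\Lambda:=\log Q,\qquad \rho_Q:=h^{-1}(\Lambda/Q),\qquad a_Q:=\Big(\frac{\Lambda}{Q\rho_Q}\Big)^{\frac12},\qquad r_0:=\inf_\Gamma r .
\]

\begin{theorem}[Ring Structure]\label{structure}
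Suppose \eqref{press} and \eqref{Lcond} hold. There are $c,C>0$ such that every rotating star with $Q$ large satisfies $Q^{c}a_Q\leq r_0\leq CQ/\Lambda$. Moreover, every sequence of rotating stars with $Q\to\infty$ has a subsequence for which there are radii $1=R_1<R_2<\cdots$, finite in number or tending to infinity, such that{\rm:}
\begin{enumerate}
\item[{\rm(a)}] If $\bar R\notin\{R_i\}$ and $Q$ is large, then $\Gamma\cap\{r\leq\bar Rr_0\}$ consists of one solid torus for each $R_i<\bar R$.
\item[{\rm(b)}] For each $i$, there are $r_{i,Q}$ with $r_{i,Q}/r_0\to R_i$ such that the rescaled density $\rho_Q^{-1}\rho(r_{i,Q}+a_Qy_1,a_Qy_2)$ of the $i$-th torus has uniformly bounded support and converges uniformly to $w_+^n$. Here $w=w_i$ is a radially decreasing solution of
\[
-\Delta w=4\pi w_+^n\quad\text{in }\R^2,\qquad w(0)>0 .
\]
\end{enumerate}
\end{theorem}

Thin polytropic rings with such cross-sections were described by formal expansions in Ostriker \cite{Ostriker}.

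\section{Estimates in the rapidly rotating regime}\label{sec:bounds}

In this section, $\rho$ is a rotating star with $Q$ large, and $c,C>0$ depend only on $p$, $L$ and $M$. We write $X\asymp X'$ if $cX\leq X'\leq CX$. The distance between $(r,z)$ and $(r',z')$ in the meridional half-plane is denoted by $d$, and $K_k$ is the kernel of Lemma \ref{kernel}. At a point of radius $r$ we split $U=U_{\rm near}+U_{\rm far}$, where $U_{\rm near}$ is generated by the mass in $\{\frac r2<r'<2r\}$.

\begin{lemma}\label{scales}
We have
\[
\sup U\asymp B(0+)\asymp\frac{\Lambda^2}{Q},\qquad m(r)\leq\frac{C\Lambda r}{Q},\qquad U_{\rm far}\leq\frac{C\Lambda^{3/2}}{Q}.
\]
Furthermore, $0<r_0\leq CQ/\Lambda$, $m(2r_0)\geq c\Lambda r_0/Q$, and $\log(r_0/a_Q)\asymp\Lambda$.
\end{lemma}

\begin{proof}
The argument has four steps.
\begin{step}
Fix $b$ with $\frac1{3(\gamma-1)}<b<1$. Consider a uniform torus of mass $M$, tube radius $Q^b$ and central radius $NQ/\Lambda$, where $N$ is a constant. Its internal energy is $O(Q^{-3b(\gamma-1)})=o(1/Q)$, and its rotational energy is at most $C\Lambda^2/(N^2Q)$. By Lemma \ref{kernel}, its gravitational energy is at most $-c\Lambda^2/(NQ)$. Taking $N$ large gives $\mathcal G_Q(\rho)\leq-c\Lambda^2/Q$. Hence
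\begin{equation}\label{Plower}
P:=\sup U\geq c\Lambda^2/Q .
\end{equation}
\end{step}

\begin{step}
The function $B$ is constant on $(0,r_0]$, and $B<U$ on $\Gamma$. Therefore
\begin{equation}\label{inner}
B(0+)\leq U(r_0,0)\leq P .
\end{equation}
Define $A$ by $QA^2=B(0+)$. Since $L(m)\geq cm^2$ and $m$ is non-decreasing,
\begin{equation}\label{mA}
\int_0^\infty m(s)^2s^{-3}\dd s\leq CA^2,\qquad m(r)\leq CAr .
\end{equation}
Given any number $\rho^*\geq\sup\rho$, put
\[
s_0:=(A/\rho^*)^{1/2},\qquad s_1:=M/A,\qquad \Lambda':=1+\log_+(s_1/s_0).
\]
The mass in $\{r'<s_0\}$ contributes at most $2\pi\rho^*s_0^2+m(s_0)/s_0\leq CA$ to $U$ at any point. If $r'\notin(\frac r2,2r)$, then $|\bx-\bx'|\geq r'/2$. By the Cauchy--Schwarz inequality on $(s_0,s_1)$ and \eqref{mA},
\begin{equation}\label{far}
U_{\rm far}\leq CA+2\int_{s_0}^\infty m(s)s^{-2}\dd s\leq CA\sqrt{\Lambda'} .
\end{equation}
For $r'\in(\frac r2,2r)$, Lemma \ref{kernel} gives $K_0\leq Cr^{-1}(1+\log_+(r/s_0)+\log_+(s_0/d))$. The last term contributes at most $C\rho^*s_0^2=CA$. As $m(2r)/r\leq CA\min\{1,s_1/r\}$, we obtain
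\begin{equation}\label{near}
U_{\rm near}\leq CA+C\,\frac{m(2r)}{r}\log_+\frac r{s_0}\leq CA+CA\Lambda'\min\Big\{1,\frac{s_1}r\Big\}.
\end{equation}
\end{step}

\begin{step}
Take $\rho^*=\sup\rho$. By \eqref{inner}, \eqref{far} and \eqref{near}, $QA^2\leq P\leq CA\Lambda'$. Together with \eqref{Plower}, this gives
\[
\frac{c\Lambda^2}{Q\Lambda'}\leq A\leq\frac{C\Lambda'}{Q},\qquad P\leq\frac{C\Lambda'^2}{Q}.
\]
Since $h(\rho^*)\leq P$ and $h(\rho)\geq p(\rho)/\rho$, \eqref{press} yields $\rho^*\leq C(1+P)^3\leq C\Lambda'^6$. The definition of $\Lambda'$ now gives $\Lambda'\leq C\Lambda+C\log\Lambda'$, so $\Lambda'\leq C\Lambda$. Thus $A\asymp\Lambda/Q$ and $P\asymp\Lambda^2/Q$, and the first three assertions follow.
\end{step}

\begin{step}
Since $P\to0$, we may now take $\rho^*=C(\Lambda^2/Q)^n$. We still have $\Lambda'\leq C\Lambda$, and now $s_0\asymp\Lambda^{-n/2}a_Q$. By \eqref{inner} and \eqref{far},
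\[
U_{\rm near}(r_0,0)\geq cA\Lambda .
\]
In particular $r_0>0$. The second bound in \eqref{near} forces $r_0\leq Cs_1\leq CQ/\Lambda$, and hence $\log_+(r_0/s_0)\leq C\Lambda$. Since also $m(2r_0)/r_0\leq CA$, the first bound in \eqref{near} forces both $m(2r_0)\geq cAr_0$ and $\log(r_0/s_0)\geq c\Lambda$. This proves the remaining assertions.
\end{step}
\end{proof}
\setcounter{step}{0}

We now measure length in units of $r_0$, mass in units of $m_0:=\Lambda r_0/Q$, and velocity in units of $\Lambda/\sqrt Q$. \emph{We use these units for the rest of the paper and keep the same letters.} The mass becomes $M/m_0$, the function $QL$ is replaced by $L(m_0\,\cdot)/m_0^2$, and the gravitational constant becomes $G$, where
\[
G:=\frac1\Lambda,\qquad \ep:=\frac{a_Q}{r_0}.
\]
We still write $U=|\bx|^{-1}*\rho$. Thus $U$, $\delta U$ and the gravitational energy are multiplied by $G$ in \eqref{EL}, \eqref{mode} and $\mathcal G_Q$. The ratio $\im\omega/\sup\Omega$ is unchanged. By Lemma \ref{scales} and \eqref{escape}, we have $\inf_\Gamma r=1$ and
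\begin{equation}\label{N}
\begin{gathered}
\log(1/\ep)\asymp\Lambda,\qquad m(2)\geq c,\qquad m(r)\leq Cr,\\
r\Omega(r)\leq C,\qquad GU\leq C,\qquad U_{\rm far}\leq C\sqrt\Lambda .
\end{gathered}
\end{equation}
Equation \eqref{EL} takes the form
\begin{equation}\label{ELf}
\ep^2\rho=f(W_+),\qquad W:=U-\frac{B+\mu}{G}\leq C\Lambda ,
\end{equation}
where $f(t)=h^{-1}(t\Lambda/Q)/\rho_Q$ in terms of the original enthalpy. The rescaled enthalpy is $h(\rho)=Gf^{-1}(\ep^2\rho)$. By \eqref{press},
\begin{equation}\label{f}
\frac{f(t)}{t^n}\to1,\qquad\frac{f'(t)}{nt^{n-1}}\to1\qquad\text{as }Q\to\infty,\text{ uniformly for }0<t\leq C\Lambda .
\end{equation}
In particular $\rho\leq C\Lambda^n\ep^{-2}$.

Finally, the rescaled profile and mass satisfy
\begin{equation}\label{Lnew}
L(m)\geq cm^2,\qquad 0\leq L'(m)\leq C(1+m)(1-m/M)^{-q}.
\end{equation}
This is immediate if $L'(m)\leq Cm$ near $0$ in \eqref{Lcond}. In the other alternative it suffices to show that $m_0\geq c$. In the original units, \eqref{escape} and Lemma \ref{scales} give $L(m(2r_0))\leq Cm_0^2$ and $m(2r_0)\asymp m_0$. Since $L(m)/m^2\to\infty$ as $m\to0$, this bounds $m_0$ from below.

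\section{Ring structure in the rapidly rotating regime}\label{sec:rings}

We fix a sequence of rotating stars with $Q\to\infty$, index it by $\ep$, and pass to subsequences without relabelling. Constants may now depend on the sequence and on the ring considered. By \eqref{N}, we may assume that
\[
G\log(1/\ep)\longrightarrow\lambda\in(0,\infty).
\]
Supports and discs are taken in the meridional half-plane.

\begin{lemma}\label{local}
For each $\bar R\geq2$ there are $\beta\in(0,1)$ and $c>0$ such that, for small $\ep$, every disc of radius $\ep^\beta$ centred at a point of $\operatorname{supp}\rho\cap\{r\leq\bar R\}$ carries mass at least $c$.
\end{lemma}

\begin{proof}
At such a point, $GU\geq B(\bar R)\geq L(m(2))/(2\bar R^2)\geq c$. On the other hand,
\[
\log_+\frac1d\leq\big(\beta+2\cdot\mathbf 1_{\{d<\ep^\beta\}}\big)\log\frac1\ep+\log_+\frac{\ep^2}d .
\]
By \eqref{N}, Lemma \ref{kernel} and the bound $\rho\leq C\Lambda^n\ep^{-2}$, we obtain
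\[
GU\leq o(1)+C\beta+C\iint_{\{d<\ep^\beta\}}\rho\dd r'\dd z' ,
\]
with $C$ independent of $\beta$. It remains to choose $\beta$ small.
\end{proof}

Since $m(r)\leq Cr$, a maximal disjoint family of these discs has boundedly many members. Hence $\operatorname{supp}\rho\cap\{r\leq\bar R\}$ is covered by boundedly many discs of radius $2\ep^\beta$. Its vertical sections are intervals centred at $z=0$, so it lies in $\{|z|\leq C\ep^\beta\}$. By a diagonal argument, $\operatorname{supp}\rho$ converges locally in the Hausdorff sense to a locally finite set of points $(R_i,0)$, where $1=R_1<R_2<\cdots$.

We call the restriction $\rho_i$ of $\rho$ to a small fixed disc about $(R_i,0)$ the \emph{$i$-th ring}, and write $U_i$ for its potential. Its diameter tends to zero, and its mass is bounded above and below. By \eqref{N},
\begin{equation}\label{rest}
U-U_i=O(\sqrt\Lambda),\qquad\nabla(U-U_i)=O(1)\qquad\text{near }(R_i,0).
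\end{equation}

Fix $i$, write $R=R_i$, and choose $(R_\ep,0)\in\operatorname{supp}\rho_i$. In the coordinates $(r,z)=(R_\ep+\ep y_1,\ep y_2)$, set
\[
\sigma_\ep(y):=\ep^2\rho_i(r,z),\qquad w_\ep(y):=W(r,z).
\]
We may assume that $\int\sigma_\ep\dd y\to\mathfrak m\in(0,\infty)$. The energy comparison in the next lemma follows the method used for thin vortex rings by Friedman--Turkington \cite{FTv}.

\begin{lemma}\label{cross}
The supports of $\sigma_\ep$ are uniformly bounded. After changing $R_\ep$ by $O(\ep)$, we have $w_\ep\to w$ in $C^1_{\rm loc}(\R^2)$, where $w$ is radial, $w'(|y|)<0$ for $y\neq0$, and $\sigma:=w_+^n$ satisfies
\begin{equation}\label{LE}
w(y)=2\int\sigma(y')\log\frac1{|y-y'|}\dd y'+{\rm const},\qquad\int\sigma\dd y=\mathfrak m .
\end{equation}
Moreover, $\Upsilon\leq C/\ep$ on the ring.
\end{lemma}

\begin{proof}
We proceed in four steps.
\begin{step}
Let $d_\ep\to0$ be the diameter of the ring and $M_\ep$ its mass. Put $F(s)=\int_0^sf^{-1}$ and
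\[
\mathcal F_\ep(\sigma):=\int F(\sigma)\dd y+\iint\sigma(y)\sigma(y')\log|y-y'|\dd y\dd y' .
\]
Let $\mathcal F$ be the same functional with $F(s)$ replaced by $s^\gamma/\gamma$. By Lemma \ref{kernel}, the internal energy and self-gravitational energy of the ring add up to
\begin{equation}\label{self}
2\pi R_\ep G\Big(\mathcal F_\ep(\sigma_\ep)-\Big(\frac{M_\ep}{2\pi R_\ep}\Big)^2\log\frac{8R_\ep}{\ep}\Big)+O(d_\ep).
\end{equation}
Here we used $r=R_\ep+O(d_\ep)$. We also used that $G\int F(\sigma_\ep)$ and $G\iint\sigma_\ep\sigma_\ep|\log(\ep|y-y'|)|$ are bounded, which follows from $\sigma_\ep\leq C\Lambda^n$.

Let $\sigma^*\geq0$ be bounded and compactly supported, with integral $\mathfrak m$. Replace $\sigma_\ep$ by the multiple $(1+o(1))\sigma^*$ which gives the ring the same mass. Then \eqref{self} holds for the new ring with error $O(\ep)$. The function $m(s)$ changes only on an interval of length $O(d_\ep+\ep)$, so by \eqref{rot} the rotational energy changes by $O(d_\ep+\ep)$. By \eqref{rest}, the same bound holds for the change in the interaction with the rest of the star. Minimality therefore gives
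\begin{equation}\label{compare}
\mathcal F_\ep(\sigma_\ep)\leq\mathcal F(\sigma^*)+o(1)+C\Lambda d_\ep .
\end{equation}
By H\"older's inequality, $\int\sigma_\ep(y')\log_+(1/|y-y'|)\dd y'\leq C\|\sigma_\ep\|_{L^\gamma}$. Hence
\begin{equation}\label{coerc}
\mathcal F_\ep(\sigma_\ep)\geq c\int\sigma_\ep^\gamma\dd y+\iint\sigma_\ep(y)\sigma_\ep(y')\log_+|y-y'|\dd y\dd y'-C .
\end{equation}
\end{step}

\begin{step}
By \eqref{compare}, the double integral in \eqref{coerc} is $o(\Lambda)$. If $d_\ep>3\ep^\beta$, Lemma \ref{local} would give two discs of mass at least $c$ at distance at least $\ep^\beta$. The double integral would then be at least $c(1-\beta)\log(1/\ep)$, which is impossible. Thus $d_\ep\leq3\ep^\beta$. The last term in \eqref{compare} now tends to zero, and both integrals in \eqref{coerc} are bounded.

By \eqref{rest}, Lemma \ref{kernel} and $|B'|\leq C$, there are constants $b_\ep$ such that
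\begin{equation}\label{weps}
w_\ep(y)=2\int\sigma_\ep(y')\log\frac1{|y-y'|}\dd y'+b_\ep+O(\Lambda\ep^\beta)\qquad\text{for }|y|\leq3\ep^{\beta-1}.
\end{equation}
Multiplying by $\sigma_\ep$, integrating, and using $\sigma_\ep w_\ep\asymp\sigma_\ep^\gamma$, we see that $b_\ep$ is bounded. Since $w_\ep\geq0$ on $\operatorname{supp}\sigma_\ep$, it follows that $\int\sigma_\ep(y')\log_+|y-y'|\dd y'\leq C$ for all $y\in\operatorname{supp}\sigma_\ep$, including $y=0$. The inequality $\log_+|y|\leq\log2+\log_+|y-y'|+\log_+|y'|$ now shows that the supports are uniformly bounded.
\end{step}

\begin{step}
By \eqref{weps}, $w_\ep$ is locally bounded. Put $U_\ep(y)=U(r,z)-U(R_\ep,0)$. Then $\nabla(w_\ep-U_\ep)=O(\ep\Lambda)$, and on bounded sets
\[
\Delta U_\ep+\frac\ep r\,\partial_1U_\ep=-4\pi f((w_\ep)_+).
\]
Interior estimates show first that $w_\ep$ is locally uniformly Lipschitz, so that the right-hand side is uniformly H\"older continuous. They then show that $U_\ep$ is precompact in $C^2_{\rm loc}$. Hence $w_\ep\to w$ in $C^1_{\rm loc}$, $U_\ep\to w-w(0)$ in $C^2_{\rm loc}$, and \eqref{LE} holds.

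By \eqref{compare}, $\mathcal F(\sigma)\leq\mathcal F(\sigma^*)$. Take $\sigma^*$ to be the symmetric decreasing rearrangement of $\sigma$. The strict Riesz inequality \cite[Theorem 3.9]{LL} applies to the logarithmic kernel on bounded sets after adding a constant. It shows that $\sigma$ is radial about some point, which lies on $y_2=0$ by evenness. We shift $R_\ep$ so that this point is the origin. Then $w'(s)=-\frac2s\int_{|y|<s}\sigma\dd y<0$.
\end{step}

\begin{step}
Since $U_\ep$ is even in $y_2$ and converges in $C^2_{\rm loc}$, the quotient $\partial_2w_\ep/y_2=\partial_2U_\ep/y_2$ converges locally uniformly to the negative continuous function $w'(|y|)/|y|$. Thus $w_\ep(y_1,0)-w_\ep(y)\asymp y_2^2$ on bounded sets.

Let $t$ be the distance from $y_1$ to the nearer endpoint of the interval $\{\sigma_\ep(\cdot,0)>0\}$. On this interval $w_\ep(y_1,0)\asymp t$, so $\int\sigma_\ep\dd y_2\asymp t^{n+1/2}$. Consequently,
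\[
m'(r)\leq C\ep^{-1}t^{n+\frac12},\qquad M-m(r)\geq c\,t^{n+\frac32}.
\]
On the ring $m$ is bounded, so \eqref{Lnew} gives $L'(m)\leq C(1+(M-m)^{-q})$. By the choice of $q$, we conclude that $\Upsilon=r^{-3}L'(m)m'\leq C/\ep$.
\end{step}
\end{proof}
\setcounter{step}{0}

\begin{proof}[Proof of Theorem \ref{structure}]
The bounds on $r_0$ are contained in Lemma \ref{scales}. The set $D:=\{w>0\}$ is a disc, of radius $a$ say, and $w'(a)<0$. By Lemma \ref{cross} and the implicit function theorem,
\begin{equation}\label{Deps}
D_\ep:=\{\sigma_\ep>0\}=\{|y|<a_\ep(y/|y|)\},\qquad a_\ep\to a\ \text{ in }C^1(\mathbb S^1).
\end{equation}
This gives (a), and (b) follows from Lemma \ref{cross} and \eqref{f}.
\end{proof}

Since $\Upsilon\leq C/\ep$, the bounded function $r^4\Omega^2$ is uniformly Lipschitz in $y_1$. We may therefore assume that $\Omega(R_\ep+\ep y_1)$ converges locally uniformly to a continuous function $\Omega_*(y_1)\geq0$. Let $\nu$ be the distribution of $\Omega_*$ under the probability measure $\mathfrak m^{-1}\sigma\dd y$, and set
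\[
g:=\frac{\lambda\mathfrak m}{R^2}>0 .
\]

\begin{lemma}\label{virial}
The measure $\nu$ is supported in $[0,2\sqrt g\,]$, and $\int v^2\dd\nu(v)=g$.
\end{lemma}

\begin{proof}
By Lemma \ref{kernel} and \eqref{rest}, both $GU_i$ and $GU$ converge to $2\lambda\mathfrak m$ uniformly on the ring. There $r^2\Omega^2\leq2B\leq2GU$, which gives the first assertion.

For the second, take the scalar product of $\nabla p(\rho)=\rho(G\nabla U+r\Omega^2\be_r)$ with $\bx$ and integrate over the ring. This gives
\[
\int\rho_ir^2\Omega^2\dd\bx=\frac G2\int\rho_iU_i\dd\bx-3\int p(\rho_i)\dd\bx-G\int\rho_i\,\bx\cdot\nabla(U-U_i)\dd\bx .
\]
The last two terms are $O(G)$, by \eqref{rest} and because $p(\rho)\leq\rho h(\rho)=G\rho w_\ep$ on the ring. Dividing by the mass and passing to the limit, we obtain $R^2\int v^2\dd\nu=\lambda\mathfrak m$.
\end{proof}

\section{The limiting problem}\label{sec:limit}

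For $\zeta$ in the upper half-plane $\CC_+$, define
\[
\mathcal S(\zeta):=\int\frac{\dd\nu(v)}{(\zeta-v)^2}.
\]
We shall see that waves with $k\approx\ep^{-\kappa}$ and $\omega=k\zeta$, where $\frac12<\kappa<1$, are governed by the dispersion relation
\begin{equation}\label{DR}
1+2g(1-\kappa)\,\mathcal S(\zeta)=0 .
\end{equation}
Relations of this form are familiar from long waves on shear flows \cite{Burns} and from kinetic theory \cite{Penrose}. The next lemma says that \eqref{DR} has a root in $\CC_+$ for some $\kappa\in(\frac12,1)$. Its proof uses the exponential representation from the Markov moment problem \cite{KN}.

\begin{lemma}\label{disp}
Let $\nu$ be any probability measure on $[0,2\sqrt g\,]$ with $\int v^2\dd\nu=g>0$. Then there is $\zeta_*\in\CC_+$ with $\re\zeta_*>0$ and $\mathcal S(\zeta_*)\in(-\infty,-1/g)$.
\end{lemma}

\begin{proof}
By scaling, we may take $g=1$. Put $\Phi(\eta)=1+\mathcal S(1+\eta)$. This function is holomorphic off $[-1,1]$, positive on $\R\setminus[-1,1]$, and equal to $1+\eta^{-2}+O(\eta^{-3})$ at infinity.

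Suppose that $\Phi$ takes no negative value in $\CC_+$. Being an open map, it does not vanish there either. Its principal argument is then a harmonic function on $\CC_+$ which is bounded by $\pi$ and has boundary value zero outside $[-1,1]$. It is therefore the Poisson integral of $\pi u$, for some $u$ supported in $[-1,1]$ with $|u|\leq1$. It follows that
\[
\log\Phi(\eta)=\int_{-1}^1\frac{u(x)}{x-\eta}\dd x ,
\]
since both sides have the same imaginary part and vanish at infinity. Comparing the coefficients of $\eta^{-2}$ gives
\[
1=-\int_{-1}^1x\,u(x)\dd x\leq\int_{-1}^1|x|\dd x=1 .
\]
Hence $u=-\operatorname{sgn}x$ almost everywhere, and $\Phi(\eta)=\eta^2/(\eta^2-1)$. Comparing the coefficients of $\eta^{-3}$ and $\eta^{-4}$ in $\Phi$, we find $\int(v-1)\dd\nu=0$ and $\int(v-1)^2\dd\nu=\frac13$. Then $\int v^2\dd\nu=\frac43$, a contradiction.

Thus $\mathcal S(\zeta_*)<-1$ for some $\zeta_*\in\CC_+$. The identity $\im\mathcal S(\zeta_*)=0$ reads $\int(\re\zeta_*-v)|\zeta_*-v|^{-4}\dd\nu=0$. Since $\nu$ is not concentrated at $0$, this gives $\re\zeta_*>0$.
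\end{proof}

\begin{remark}
If $\nu$ is uniform on $[0,\sqrt{3g}\,]$, then \eqref{DR} has a root in $\CC_+$ exactly when $\kappa<\frac58$. Thus shear removes the unstable root at shorter wavelengths, and $\kappa$ has to be chosen according to $\nu$.
\end{remark}

We next consider perturbations of the cross-section. Define the complex Hilbert spaces
\[
Y:=L^2(D,\,nw^{n-1}\dd y),\qquad V:=\Big\{\chi\in Y\cap H^1_{\rm loc}(D)\,\Big|\,\int_D\sigma|\nabla\chi|^2\dd y<\infty\Big\},
\]
and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $Y$. The embedding $V\subset Y$ is compact by Lemma \ref{embed}. Let $P_1$ and $P_2$ be the orthogonal projections of $Y$ onto the constants and onto ${\rm span}\{\partial_1w,\partial_2w\}$. These subspaces are orthogonal, since $\langle\partial_jw,1\rangle=\int\partial_j\sigma=0$. Put $P_3=I-P_1-P_2$ and
\[
(\mathcal Lv)(y):=v(y)-2\int_D\log\frac1{|y-y'|}\,v(y')\,nw(y')^{n-1}\dd y' .
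\]
Since $w^{n-1}\in L^s(D)$ for some $s>1$, the operator $I-\mathcal L$ is self-adjoint and Hilbert--Schmidt on $Y$. Differentiating \eqref{LE} gives $\mathcal LP_2=0$. The following non-degeneracy property is known for $n>1$ (see \cite{DY}), and we include a proof valid for all $n>0$.

\begin{lemma}\label{nondeg}
The operator $P_3\mathcal LP_3$ is invertible on $P_3Y$.
\end{lemma}

\begin{proof}
By the Fredholm alternative, it is enough to prove injectivity. Let $v\in P_3Y$ satisfy $P_3\mathcal Lv=0$. As $P_2\mathcal L=0$, the function $\mathcal Lv$ is constant. This identity extends $v$ to $\R^2$ as a constant plus the logarithmic potential of a density of mean zero. The extension is bounded and solves $-\Delta v=4\pi nw^{n-1}\mathbf 1_Dv$.

Let $v_l(s)$, $s=|y|$, be its Fourier coefficients in the polar angle. They solve ordinary differential equations whose coefficients are locally integrable for $s>0$. The solutions with $l=0$ that are regular at the origin are the multiples of $w+\frac{n-1}2sw'$, which comes from the scaling of the equation for $w$. This function behaves like $-2\mathfrak m\log s$ at infinity, so $v_0=0$.

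For $|l|\geq1$, we have $v_l=O(s^{|l|})$ at $0$, and $v_l$ is a multiple of $s^{-|l|}$ outside $D$. Since $w'<0$ solves the equation with $l=1$, the quotient $\varphi=v_l/w'$ satisfies $(sw'^2\varphi')'=(l^2-1)w'^2\varphi/s$. Multiply by $\bar\varphi$ and integrate. The boundary terms vanish, and we obtain
\[
\int_0^\infty w'^2\Big(s|\varphi'|^2+\frac{l^2-1}{s}|\varphi|^2\Big)\dd s=0 .
\]
Hence $v_l=0$ for $|l|\geq2$, and $v_{\pm1}$ are multiples of $w'$. So $v\in P_2Y\cap P_3Y=\{0\}$.
\end{proof}

The inertia of the gas is described by the following sesquilinear form on $V$:
\[
\mathfrak a_\zeta[\chi,\phi]:=\int_D\frac{\sigma\,\nabla\chi\cdot\nabla\bar\phi}{(\zeta-\Omega_*)^2}\dd y+\frac{\mathfrak m\,\mathcal S(\zeta)}{R^2}\,P_1\chi\,\overline{P_1\phi}.
\]

\begin{lemma}\label{inertia}
There is a set $\mathcal E\subset\CC_+$, with no accumulation point in $\CC_+$, outside which $\mathfrak a_\zeta$ defines an isomorphism from $V$ to its antidual. For $\zeta\notin\mathcal E$, define $T(\zeta):Y\to V$ by $\mathfrak a_\zeta[T(\zeta)v,\phi]=\langle v,\phi\rangle$. Then{\rm:}
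\begin{enumerate}
\item[{\rm(a)}] $\mathcal S(\zeta)\neq0$, $T(\zeta)$ is holomorphic and commutes with $P_1$, and
\[
T(\zeta)P_1=\frac{R^2\|1\|^2}{\mathfrak m\,\mathcal S(\zeta)}P_1 .
\]
\item[{\rm(b)}] For any linear map $\mathcal B$ of $P_2Y$, the zeros of $\det(\mathcal B-P_2T(\zeta)P_2)$ in $\CC_+\setminus\mathcal E$ are isolated.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\zeta\in\CC_+$, choose a smooth function $b$ on $\overline D$ with $|b-(\zeta-\Omega_*)^{-2}|\leq\frac12|\zeta-\Omega_*|^{-2}$. Multiplication by $b$ is an automorphism of $V$. Since $\sigma\leq Cw^{n-1}$,
\[
\re\,\mathfrak a_\zeta[\chi,b\chi]\geq c\int_D\sigma|\nabla\chi|^2\dd y-C\|\chi\|^2 .
\]
By the compact embedding, $\mathfrak a_\zeta$ is Fredholm of index zero. As $|\zeta|\to\infty$, the form $\zeta^2\mathfrak a_\zeta$ converges in norm to
\[
\int_D\sigma\nabla\chi\cdot\nabla\bar\phi\dd y+\mathfrak mR^{-2}P_1\chi\,\overline{P_1\phi}.
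\]
This form is positive definite, and hence coercive by the compact embedding. So $\mathfrak a_\zeta$ is invertible for large $|\zeta|$, and the analytic Fredholm theorem provides $\mathcal E$.

Both $\mathfrak a_\zeta$ and $\langle\cdot,\cdot\rangle$ split with respect to $P_1$ and $I-P_1$, which gives (a). Finally, $\zeta^{-2}P_2T(\zeta)P_2$ converges at infinity to a positive definite map of $P_2Y$. The determinant in (b) is therefore not identically zero on the connected set $\CC_+\setminus\mathcal E$.
\end{proof}

\section{Instability in the rapidly rotating regime}\label{sec:instab}

We continue with the subsequence of \S\ref{sec:rings}, chosen by a diagonal argument so that its conclusions hold for every ring. A subscript $i$ indicates the ring when needed.

\begin{lemma}\label{modes}
There exist $\kappa\in(\frac12,1)$ and $\zeta_0\in\CC_+$ with the following property. For any integers $k=k_\ep\in[\ep^{-\kappa},3\ep^{-\kappa}]$, there is a further subsequence along which the star has a growing mode with wavenumber $k$ and frequency $k\zeta_\ep$, where $\zeta_\ep\to\zeta_0$.
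\end{lemma}

\begin{proof}
The construction takes six steps.

\begin{step}[Choice of parameters]
Apply Lemma \ref{disp} to the first ring, as Lemma \ref{virial} allows. Let $\mathcal O$ be an open disc about $\zeta_*$ whose closure lies in the open first quadrant. Since $\Omega\leq C/r$, we can fix $\bar R>1$, different from all $R_i$, such that
\begin{equation}\label{slow}
\Omega(r)\leq\tfrac14\re\zeta\qquad\text{for }r\geq\bar R,\ \zeta\in\mathcal O .
\end{equation}
Let $N$ be the number of rings with $R_i<\bar R$. By the open mapping theorem, $\mathcal S_1(\zeta)\in(-\infty,-1/g_1)$ for uncountably many $\zeta\in\mathcal O$. Choose such a point $\zeta_0$ outside $\mathcal E_1\cup\dots\cup\mathcal E_N$, and define $\kappa\in(\frac12,1)$ by
\begin{equation}\label{root}
1+2g_1(1-\kappa)\mathcal S_1(\zeta_0)=0 .
\end{equation}
From now on $\omega=k\zeta$, where $\zeta$ ranges over a closed disc $\mathcal O_0\subset\mathcal O$ centred at $\zeta_0$ which avoids $\mathcal E_1,\dots,\mathcal E_N$. Put $\tau:=k\ep$. Since $\frac12<\kappa<1$,
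\begin{equation}\label{small}
\tau\Lambda\longrightarrow0,\qquad\frac{\ep\Lambda}{\tau^2}=\frac{\Lambda}{\ep k^2}\longrightarrow0 .
\end{equation}

On each ring, define $Y_\ep$, $V_\ep$, $P_j^\ep$ and $\mathcal L_\ep$ as in \S\ref{sec:limit}, with $D$, $w$, $\sigma$ and $nw^{n-1}$ replaced by $D_\ep$, $w_\ep$, $\sigma_\ep$ and $f'(w_\ep)$. By \eqref{Deps}, the map $\Psi_\ep(y)=a^{-1}a_\ep(y/|y|)\,y$ takes $D$ onto $D_\ep$, and the Lipschitz constant of $\Psi_\ep-{\rm id}$ tends to zero. The $C^1$ convergence of $w_\ep$ and $w'(a)<0$ imply that $(w_\ep\circ\Psi_\ep)/w\to1$ uniformly on $D$. We identify $Y_\ep$ with $Y$, and $V_\ep$ with $V$, by composition with $\Psi_\ep$. By \eqref{f}, the inner products converge in norm, and so do $P_j^\ep\to P_j$ and $\mathcal L_\ep\to\mathcal L$.

Our unknown is $\boldsymbol v=(v_1,\dots,v_N)\in Y_1\oplus\dots\oplus Y_N$. On the $i$-th ring we set, with $v=v_i$,
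\begin{equation}\label{ansatz}
\delta\rho:=\ep^{-2}\frac{R_\ep}{r}f'(w_\ep)\,v\,e^{ik\theta},\qquad\text{so that}\qquad h'(\rho)\,\delta\rho=G\frac{R_\ep}r\,v\,e^{ik\theta}.
\end{equation}
Let $\delta U_i$ be the Newtonian potential of this density, and let $\delta U_{\rm in}=\sum_{i\leq N}\delta U_i$.
\end{step}

\begin{step}[The outer region]
Let $H$ be the space of fields of wavenumber $k$ in $L^2(\Gamma\cap\{r>\bar R\},\rho\dd\bx)$. On the admissible fields in $H$, consider the quadratic form
\[
\int\big(h'(\rho)|\delta\rho|^2+\rho(\Upsilon-4\Omega^2)|\xi_r|^2\big)\dd\bx-\frac G{4\pi}\int_{\R^3}|\nabla\delta U|^2\dd\bx ,
\]
where $\delta U$ is given by \eqref{dU}. Its domain contains the smooth compactly supported fields. The terms containing $h'$ and $\Upsilon$ are non-negative and closed. For each fixed $\ep$ the other terms are bounded on $H$, since $\|\nabla\delta U\|_{L^2}\leq4\pi\|\rho\bxi\|_{L^2}$. The form therefore defines a self-adjoint operator $\mathcal A$ on $H$.

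Equation \eqref{mode} holds in the outer region provided that
\begin{equation}\label{outer}
(\omega-k\Omega)^2\bxi+2i(\omega-k\Omega)\Omega\,\be_z\times\bxi-\mathcal A\bxi=-G\nabla\delta U_{\rm in}.
\end{equation}
The map $\bxi\mapsto i\be_z\times\bxi$ is Hermitian and has norm one. By \eqref{slow}, the imaginary part of the inner product of the left-hand side with $\bxi$ is at least
\[
2\im\omega\int\rho\,\big(\re\omega-(k+1)\Omega\big)|\bxi|^2\dd\bx\geq ck^2\|\bxi\|_H^2 .
\]
The adjoint operator satisfies the same estimate with the opposite sign. Hence \eqref{outer} has a unique solution $\bxi_{\rm out}$. It is holomorphic in $\zeta$ and satisfies $\|\bxi_{\rm out}\|_H\leq C\|\nabla\delta U_{\rm in}\|_H$. We write $\delta U_{\rm out}$ for its potential \eqref{dU}.

Each ring is at distance at least $c$ from the other rings and from the outer region. Also $\int\rho(1+|\bx|)^{-4}\dd\bx\leq C$ by \eqref{N}. Thus $\|\bxi_{\rm out}\|_H\leq C\|\boldsymbol v\|$, and the function
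\[
\delta U_{\rm out}+\sum_{j\neq i}\delta U_j
\]
is bounded in $C^2$ on the $i$-th ring by $C\|\boldsymbol v\|$. It is proportional to $e^{ik\theta}$, so it is in fact $O(k^{-2}\|\boldsymbol v\|)$ there. Multiplying it by $-Ge^{-ik\theta}$ on each ring defines an operator $\mathcal R_\ep(\zeta)$ on $\bigoplus Y_i$, holomorphic in $\zeta$, with
\begin{equation}\label{Rbound}
\|\mathcal R_\ep(\zeta)\|\leq Ck^{-2}\leq C\ep=o(\tau^2).
\end{equation}
\end{step}

\begin{step}[Pressure and gravity on a ring]
By Lemma \ref{kernel}, for $y,y'\in D_\ep$ and any integer $l\geq0$, both $R_\ep K_l$ and $r'K_l$ are equal to
\begin{equation}\label{Kexp}
2\log\frac1{|y-y'|}+\ell_l+O\big(l^2\ep^2\Lambda+\ep\Lambda+\ep\big|\log|y-y'|\big|\big),\qquad\ell_l:=2\log\frac{8R_\ep}\ep-c_l .
\end{equation}
Since $c_k=2\log k+O(1)$, we have $G\ell_k\to2\lambda(1-\kappa)$.

Write $h'(\rho)\delta\rho-G(\delta U_{\rm in}+\delta U_{\rm out})=\psi e^{ik\theta}$ on the ring. By \eqref{ansatz} and \eqref{Kexp} with $l=k$,
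\begin{equation}\label{psi1}
\psi=G\mathcal L_\ep v-G\ell_k\|1\|_{Y_\ep}^2P_1^\ep v+\mathcal C_\ep v+(\mathcal R_\ep(\zeta)\boldsymbol v)_i .
\end{equation}
The operator $\mathcal C_\ep$ collects the error in \eqref{Kexp} and the multiplier $G(R_\ep/r-1)$. It does not depend on $\zeta$. Estimating the kernel in the Hilbert--Schmidt norm, and using $G\Lambda=1$, we find
\begin{equation}\label{Cbound}
\|\mathcal C_\ep\|\leq C(\tau^2+\ep)\leq C\tau^2 .
\end{equation}

We also need to know that translations of the cross-section are almost in the kernel of $\mathcal L_\ep$. Differentiating $U_i=|\bx|^{-1}*\rho_i$ with $\partial_{x_1}+i\partial_{x_2}$ and with $\partial_z$ gives
\[
\partial_rU_i=\iint K_1\,\partial_r\rho_i\,r'\dd r'\dd z',\qquad\partial_zU_i=\iint K_0\,\partial_z\rho_i\,r'\dd r'\dd z' .
\]
By \eqref{rest} and $|B'|\leq C$, we have $\nabla_yw_\ep=\nabla_yU_i+O(\ep\Lambda)$. Now apply \eqref{Kexp} with $l=0,1$, and note that $\partial_j\sigma_\ep=f'(w_\ep)\partial_jw_\ep$ has integral zero. We obtain $\mathcal L_\ep\partial_jw_\ep=O(\ep\Lambda)$. Since $\mathcal L_\ep$ is self-adjoint on $Y_\ep$, \eqref{small} gives
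\begin{equation}\label{transl}
\|\mathcal L_\ep P_2^\ep\|+\|P_2^\ep\mathcal L_\ep\|\leq C\ep\Lambda=o(\tau^2).
\end{equation}
\end{step}

\begin{step}[The continuity equation on a ring]
Since $\Upsilon\leq C/\ep=o(k^2)$, the matrix $k^{-2}\mathsf M$ converges to $(\zeta-\Omega_*)^2I$, uniformly on the ring and in $\zeta\in\mathcal O_0$. Thus \eqref{mode} holds on the ring if we set
\begin{equation}\label{xi}
\bxi:=\mathsf M^{-1}\nabla(\psi e^{ik\theta}).
\end{equation}
It remains to impose $\psi\in V_\ep$ and \eqref{cont}. Only the $k$-th Fourier coefficient in $\theta$ of the test function matters in \eqref{cont}, and this coefficient belongs to $V_\ep$.

Let $Z_\ep:=P_1^\ep+\tau(I-P_1^\ep)$, which is an automorphism of $V_\ep$ and is self-adjoint on $Y_\ep$. In cylindrical components,
\[
\nabla\big(e^{ik\theta}Z_\ep\chi\big)=ke^{ik\theta}\,\mathsf D_\ep\chi,\qquad\mathsf D_\ep\chi:=\Big(\partial_1\chi,\ \frac irZ_\ep\chi,\ \partial_2\chi\Big).
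\]
Write $\psi=Z_\ep\chi$ and test with $e^{ik\theta}Z_\ep\phi$. Then \eqref{cont} becomes
\[
\int_{D_\ep}\frac r{R_\ep}\,\sigma_\ep\,\big(k^2\mathsf M^{-1}\mathsf D_\ep\chi\big)\cdot\overline{\mathsf D_\ep\phi}\dd y=\langle Z_\ep v,\phi\rangle_{Y_\ep}\qquad\text{for all }\phi\in V_\ep .
\]
Since $Z_\ep\to P_1$ on $Y$, the form on the left converges to $\mathfrak a_\zeta$ in norm, uniformly on $\mathcal O_0$. By Lemma \ref{inertia}, it is invertible for small $\ep$. The continuity equation is therefore equivalent to
\begin{equation}\label{psi2}
\psi=Z_\ep T_\ep(\zeta)Z_\ep v ,
\end{equation}
where $T_\ep(\zeta):Y\to V$ is holomorphic in $\zeta$ and converges to $T(\zeta)$ in norm, uniformly on $\mathcal O_0$.
\end{step}

\begin{step}[Passage to the limit]
Equating \eqref{psi1} and \eqref{psi2} on every ring, we obtain the equation $\mathcal D_\ep(\zeta)\boldsymbol v=0$, where
\[
\mathcal D_\ep(\zeta):=\bigoplus_{i=1}^N\Big(G\mathcal L_\ep-G\ell_k\|1\|^2_{Y_\ep}P_1^\ep+\mathcal C_\ep-Z_\ep T_\ep(\zeta)Z_\ep\Big)+\mathcal R_\ep(\zeta).
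\]
This operator has a different size on each of the three subspaces. We multiply it on both sides by the invertible operator which acts on each ring as
\[
S_\ep:=P_1^\ep+\tau^{-1}P_2^\ep+G^{-1/2}P_3^\ep .
\]
By \eqref{small}, $\|S_\ep\|\leq C/\tau$ and $\tau G^{-1/2}\to0$. We now take limits in operator norm, term by term.
\begin{enumerate}
\item[(i)] By \eqref{Rbound}, $S_\ep\mathcal R_\ep S_\ep\to0$.
\item[(ii)] By \eqref{transl} and $G\to0$, $S_\ep G\mathcal L_\ep S_\ep\to P_3\mathcal LP_3$.
\item[(iii)] By \eqref{Cbound}, $S_\ep\mathcal C_\ep S_\ep=\tau^{-2}P_2^\ep\mathcal C_\ep P_2^\ep+o(1)$ is bounded. Along a subsequence it converges to an operator $\mathcal B=P_2\mathcal BP_2$, which is independent of $\zeta$.
\item[(iv)] We have $S_\ep P_1^\ep S_\ep=P_1^\ep$ and $S_\ep Z_\ep=Z_\ep S_\ep\to P_1+P_2$.
\end{enumerate}
Using Lemma \ref{inertia}(a) and $g=\lambda\mathfrak m/R^2$, we conclude that $S_\ep\mathcal D_\ep(\zeta)S_\ep$ converges, uniformly on $\mathcal O_0$, to the direct sum over the rings of
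\begin{equation}\label{limitop}
-\frac{R^2\|1\|^2}{\mathfrak m\,\mathcal S(\zeta)}\big(1+2g(1-\kappa)\mathcal S(\zeta)\big)P_1+\big(\mathcal B-P_2T(\zeta)P_2\big)+P_3\mathcal LP_3 .
\end{equation}
\end{step}

\begin{step}[Conclusion]
By Lemma \ref{nondeg}, the block of $S_\ep\mathcal D_\ep(\zeta)S_\ep$ on $\bigoplus P_3Y_i$ is invertible for small $\ep$. Its Schur complement is a holomorphic $3N\times3N$ matrix. The determinant of this matrix converges uniformly on $\mathcal O_0$ to the product, over all rings, of the determinants of the first two blocks in \eqref{limitop}.

The product vanishes at $\zeta_0$ by \eqref{root}. It does not vanish identically, by Lemma \ref{inertia}(b) and because each $\mathcal S_i$ is non-constant. By Hurwitz's theorem, there are $\zeta_\ep\to\zeta_0$ and $\boldsymbol v\neq0$ with $\mathcal D_\ep(\zeta_\ep)\boldsymbol v=0$.

Define $\bxi$ by \eqref{xi} on the rings and by $\bxi_{\rm out}$ in the outer region. By \eqref{psi2}, $\psi\in V_\ep$ and \eqref{cont} holds on each ring, so $\bxi$ is admissible. Smooth functions belong to $V_\ep$. Hence \eqref{cont} also shows that $\delta\rho=-\nabla\cdot(\rho\bxi)$ in $\mathcal D'(\R^3)$ for each ring, so that $\delta U_i$ agrees with \eqref{dU}. Therefore \eqref{mode} holds throughout $\Gamma$, and $\delta\rho\not\equiv0$ by \eqref{ansatz}.
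\end{step}
\end{proof}
\setcounter{step}{0}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{N}, there is $\delta>0$, depending only on $p$, $L$ and $M$, such that $\ep\leq Q^{-2\delta}$ for every rotating star with $Q$ large. Suppose that the conclusion fails, with this $\delta$, along a sequence of stars with $Q\to\infty$. Pass to the subsequence of \S\ref{sec:rings}, and take $\kappa$ and $\zeta_0$ from Lemma \ref{modes}.

The integer $k_0=\lceil\ep^{-\kappa}\rceil$ satisfies $k_0\geq Q^\delta$. For each star there is then an integer $k\in[k_0,2k_0]$ for which no growing mode satisfies $\im\omega\geq Q^\delta\sup_\Gamma\Omega$. Apply Lemma \ref{modes} to these integers. Since $\sup_\Gamma\Omega\leq C$ in our units, we obtain along a subsequence growing modes with wavenumber $k$ and
\[
\frac{\im\omega}{\sup_\Gamma\Omega}\geq c\,\ep^{-\kappa}\im\zeta_0\geq\ep^{-1/2}\geq Q^\delta
\]
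for small $\ep$. This contradicts the choice of $k$.
\end{proof}

\appendix

\section{Kernel estimates and a compact embedding}

The Newtonian potential of a density $\varrho(r,z)e^{ik\theta}$ is $e^{ik\theta}\iint K_k\,\varrho(r',z')\,r'\dd r'\dd z'$, where
\[
K_k:=\frac1{\sqrt{rr'}}\,E_k\Big(\frac d{\sqrt{rr'}}\Big),\qquad E_k(\eta):=\int_0^{2\pi}\frac{\cos k\varphi\dd\varphi}{\sqrt{\eta^2+4\sin^2(\varphi/2)}},
\]
and $d=|(r,z)-(r',z')|$.

\begin{lemma}\label{kernel}
We have $0<E_0(\eta)\leq C(1+\log_+(1/\eta))$ for all $\eta>0$. For $0<\eta\leq\frac12$ and integers $k\geq0$,
\[
\Big|E_k(\eta)-2\log\frac8\eta+c_k\Big|\leq C(1+k^2)\,\eta^2\log\frac1\eta,\qquad c_k:=\sum_{j=1}^k\frac4{2j-1},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
For $k=0$, this is the classical expansion of the complete elliptic integral of the first kind near modulus one. Together with $E_0\leq2\pi/\eta$, it gives the first bound. For $k\geq1$,
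\[
E_0(\eta)-E_k(\eta)=\int_0^{2\pi}\frac{2\sin^2(k\varphi/2)\dd\varphi}{\sqrt{\eta^2+4\sin^2(\varphi/2)}}.
\]
At $\eta=0$ this integral equals $c_k$, because $\sin^2(kx)/\sin x=\sum_{j=1}^k\sin((2j-1)x)$. For $\eta>0$, it differs from $c_k$ by at most
\[
C\int_0^\pi k^2\varphi^2\min\Big\{\frac1\varphi,\frac{\eta^2}{\varphi^3}\Big\}\dd\varphi\leq Ck^2\eta^2\log\frac1\eta .\qedhere
\]
\end{proof}

\begin{lemma}\label{embed}
For every $n>0$, the embedding $V\subset Y$ of \S{\rm\ref{sec:limit}} is compact.
\end{lemma}

\begin{proof}
Let $t=a-|y|$, so that $w\asymp t$ on $D$. Along almost every ray, for $0<t<\frac a4<t_1<\frac a2$,
\[
|\chi(t)|^2\leq2|\chi(t_1)|^2+2\Big(\int_t^as^{-n}\dd s\Big)\int_0^{a/2}s^n|\partial_s\chi|^2\dd s .
\]
Average over $t_1$ and over the rays. The function $t^{n-1}(1+\int_t^as^{-n}\dd s)$ is integrable at $t=0$. Hence the $Y$-norm of $\chi$ on the layer $\{t<t_0\}$ tends to zero as $t_0\to0$, uniformly on bounded subsets of $V$. Away from the boundary, Rellich's theorem applies.
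\end{proof}

\end{document}
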